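\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{problem}{Problem}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}
\begin{document}
\title{Ordered curvature, symmetry, and a Hopf Lemma in measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Alexandrov \cite{A} showed that a closed embedded hypersurface of constant
mean curvature has a plane of symmetry in every direction, and so is a
sphere. Following \cite{L1}, Li and Nirenberg \cite{LN1,LN2} asked what
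survives when the curvature is merely ordered in one direction.

Write points of $\R^{n+1}$ as $(x,z)$, $x\in\R^n$, and call the
$z$-direction vertical. Let $M$ be a compact connected embedded
hypersurface without boundary, enclosing the open set $G$. Its principal
curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$ are taken positive for
spheres. Throughout, $g$ is a symmetric $C^3$ function on an open convex
symmetric set $\Gamma\supset\kappa(M)$, with
$$
\frac{\partial g}{\partial\kappa_i}>0\quad\mbox{in }\Gamma,\qquad 1\le i\le n.
$$

\noindent{\bf Main Assumption.} If $(x,a),(x,b)\in M$, $a<b$, and the open
segment between these points lies in $G$, then
$g(\kappa(x,b))\le g(\kappa(x,a))$.

\medskip

We call $M$ \emph{symmetric} if it is invariant under reflection in some
hyperplane $z=\mbox{constant}$. The curve in \cite[Fig.~4]{LN1} shows that
the Main Assumption does not by itself give symmetry. Li and Nirenberg
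introduced three supplementary conditions.

\medskip
\noindent{\bf Condition S.} Every vertical tangent hyperplane of $M$ is a
supporting hyperplane.

\noindent{\bf Condition T.} No vertical line has contact of infinite order
with $M$.

\noindent{\bf Condition LC.} Near each point with a vertical tangent
hyperplane, the inward height of $M$ over that hyperplane is convex in $z$.

\begin{thm}[\cite{LN1}]\label{curves}
A $C^2$ curve $(n=1)$ satisfying the Main Assumption and Condition S is
symmetric.
\end{thm}

In higher dimensions, \cite[Theorem 1.3]{LN1} announces symmetry for the
mean curvature under Conditions S and T. The sequel proves

\begin{thm}[\cite{LN2}]\label{old}
If $g$ is concave, and $M$ is smooth and satisfies the Main Assumption and
Conditions T and LC, then $M$ is symmetric.
\end{thm}

Later progress has rested on variational structure. For the mean curvature,
Li, Yan and Yao \cite{LYY} proved that Condition S suffices, as does a
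weaker Condition S$'$ in which exterior vertical cylinders replace the
supporting hyperplanes. Ghomi \cite{G} treated the higher mean curvatures
of convex hypersurfaces. Li \cite[Conjecture 3]{L2} conjectured that
Condition S or S$'$ suffices for every concave $g$. All these statements
involve a convexity hypothesis on $M$. Our first result involves none.
Let $\nu$ be the outer unit normal.

\medskip
\noindent{\bf Condition F.} The function $\nu_{n+1}$ on $M$ has no zero of
infinite order.
\medskip

If $M$ is locally a graph $x_n=\phi(x_1,\dots,x_{n-1},z)$, then $\nu_{n+1}$
is a nonvanishing multiple of $\phi_z$. So Condition F says that $M$
nowhere has contact of infinite order with a vertical cylinder, of any
cross section. It follows from Condition T, but unlike T it allows $M$ to
contain vertical segments. Our main result is

\begin{thm}\label{main}
Let $n\ge1$. A $C^\infty$ hypersurface satisfying the Main Assumption and
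Condition F is symmetric.
\end{thm}

\begin{rem}
In particular Condition T alone suffices. Thus Condition S may be deleted
from \cite[Theorem 1.3]{LN1}, and both Condition LC and the concavity of
$g$ from Theorem \ref{old}. By the example mentioned above, Condition F
cannot be deleted in turn.
\end{rem}

For surfaces we also allow contact of infinite order, and obtain the
analogue of Theorem \ref{curves} for all $g$.

\begin{thm}\label{surf}
Let $n=2$, and let $M$ be a $C^4$ surface satisfying the Main Assumption.
Suppose that no vertical line tangent to $M$ meets $G$, as is the case
under Condition S or S$\,'$. Then $M$ is symmetric.
\end{thm}

This proves Li's conjecture for $C^4$ surfaces in $\R^3$, without concavity.

As in \cite{LYY}, we study the heights of the midpoints of vertical chords.
Their supremum is the level at which Alexandrov's moving plane stops. In
Section 2 we obtain an integral inequality near that level, for arbitrary
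$M$ and $g$. Together with an isoperimetric lemma (Section 3) it gives a
substitute for the Hopf Lemma (Section 4): near a point of tangency, the
chords which are almost, but not exactly, bisected by the plane occupy a set
whose measure decays faster than any given power. In Section 5 we show that
under Condition F this forces symmetry. Theorem \ref{surf} is proved in
Section 6, which uses only Section 2. Two problems are stated in Section 7.

\section{An integral inequality for chords}

In this section $M$ is $C^3$ and satisfies the Main Assumption. Let $e$ be
the upward unit vector. Extend $A=d\nu$ to a symmetric matrix on
$\R^{n+1}$ by $A\nu=0$, and put
$$
H=\mathrm{tr}\,A,\qquad L=A-\tfrac12H\,\nu\otimes\nu,\qquad p=\nu\cdot e .
$$
A \emph{triple} is a point $(x,a,b)\in\R^{n+2}$, $a\le b$, whose two
\emph{ends} $(x,a)$, $(x,b)$ lie on $M$ and satisfy $p(x,a)\le0\le p(x,b)$.
Triples form a compact set. For a triple, $\nu,A,H,L,p$ denote the values
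at the upper end. A tilde denotes the corresponding value, at the image of
the lower end, for the mirror image of $M$ in $z=0$. Thus
$p,\tilde p\ge0$. Set
$$
w=a+b,\qquad\delta=\nu-\tilde\nu .
$$

A \emph{chord} is a triple with $p,\tilde p>0$ and
$\{x\}\times(a,b)\subset G$. Chords form an $n$-manifold $\CC$ with local
coordinate $x$. By Sard's theorem their ends form an open set of full
measure in $\{p\ne0\}\subset M$. So a function on $\CC$ is also a function
almost everywhere on $\{p\ne0\}$. At either end, $dx$ is $|p|$ times the
area element of $M$. On $\CC$ define
$$
E=|\delta|^2\Big(\frac1p+\frac1{\tilde p}\Big).
$$
We have $Db=-\nu'/p$ and $Da=\tilde\nu'/\tilde p$, where a prime denotes
the horizontal part. Hence $\tilde p\,dw(\xi)=-\delta\cdot\xi$ for $\xi$
tangent to $M$ at the upper end, and similarly at the lower end. Let
$\nabla,\tilde\nabla$ be the gradients on $M$ at the two ends. Since
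$|p-\tilde p|\le|\delta|$,
\begin{equation}\label{elem}
p|\nabla w|+\tilde p|\tilde\nabla w|\le2|\delta|+E,\qquad
\tilde p\le2p+4E .
\end{equation}

We translate $M$ once and for all so that $\sup_\CC w=0$. Let $\KK$ be the
compact set of triples with $w\ge0$, and $M_0$ the set of ends of chords
with $w=0$.

\begin{lem}\label{plane}
{\rm(i)} $p\ge0$ on $M\cap\{z>0\}$.

{\rm(ii)} $\delta=0$ on $\KK$, and a triple in $\KK$ with $p>0$ is a chord.

{\rm(iii)} $M_0$ is open and closed in $\{p\ne0\}$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{mono}
(x,z)\in G,\quad|z'|\le z\quad\Longrightarrow\quad(x,z')\in G .
\end{equation}
For almost every $x$ this follows from $w\le0$ on $\CC$. It extends to all
$x$ because $G$ is the interior of $\overline G$. This gives (i).

Let $(x,a,b)\in\KK$. If $a=b$, then $\nu$ is horizontal and $\delta=0$. If
$a<b$, then by (\ref{mono}) the reflection $z\mapsto a+b-z$ maps the part
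of $G$ near $(x,b)$ into $G$, so again $\delta=0$. If $p>0$, (\ref{mono})
gives $\{x\}\times(-b,b)\subset G$, so $a=-b$ and we have a chord.

By (ii), $M_0$ is closed in $\{p\neq0\}$. At a chord with $w=0$ the graph
of $b$ touches that of $-a$ from below. The Main Assumption and the strong
maximum principle give $b=-a$ nearby. So $M_0$ is open.
\end{proof}

For a symmetric matrix $\Theta$ and unit vectors $\xi,\eta\in\R^{n+1}$, put
$Y(\xi)=\Theta\xi-\frac12(\Theta\xi\cdot\xi)\xi$ and
\begin{equation}\label{Q}
Q(\xi,\eta):=(Y(\xi)-Y(\eta))\cdot\xi
=\tfrac12\Theta(\xi-\eta)\cdot(\xi-\eta)
-\tfrac14(\Theta\eta\cdot\eta)|\xi-\eta|^2 .
\end{equation}
Let $Z=Y(\nu)-Y(\tilde\nu)$, and let $X=X_\Theta=Z'$, a vector field on
$\CC$. For $\Theta=2I$ this is the field used in \cite{LYY}.

\begin{lem}\label{ident}
For constant $\Theta$ we have $\dv X=\Theta:(L-\tilde L)$ and
$$
X\cdot Db=Z\cdot e-\frac{Q(\nu,\tilde\nu)}p,\qquad
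X\cdot Da=-Z\cdot e-\frac{Q(\tilde\nu,\nu)}{\tilde p}.
$$
\end{lem}

\begin{proof}
Extend $\nu$ to be independent of $z$. Then
$D\nu=A+\partial_\nu\nu\otimes\nu$ and $\dv\nu=H$. Therefore
$$
\dv(\Theta\nu)=\Theta:A+\Theta\nu\cdot\partial_\nu\nu,\qquad
\dv\big((\Theta\nu\cdot\nu)\nu\big)
=H\,\Theta\nu\cdot\nu+2\Theta\nu\cdot\partial_\nu\nu .
$$
So $\dv Y(\nu)=\Theta:L$, and likewise for $\tilde\nu$. The other two
formulas follow from (\ref{Q}) and the expressions for $Db$ and $Da$.
\end{proof}

In particular, along $X_\Theta$ both ends of a chord move with speed at
most $C|\Theta|(|\delta|+E)$. Now let $\Theta=\sum\theta_i\Theta_i$, with
constant matrices $\Theta_i$ and $C^1$ functions $\theta_i$ on $\R^{n+2}$.
Then
\begin{equation}\label{var}
\dv X=\Theta:(L-\tilde L)+\sum X_{\Theta_i}\cdot D\theta_i
=\Theta:(L-\tilde L)+O(|\delta|+E).
\end{equation}
We call $\Theta$ \emph{elliptic} if, on $\KK$,
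$$
\Theta\xi\cdot\xi>\tfrac12(\Theta\nu\cdot\nu)|\xi|^2
\quad\mbox{whenever }0\ne\xi\perp\nu .
$$

Without convexity two chords may merge, and $w$ then jumps. The next
proposition says that the jumps have a favourable sign, much like shocks
obeying an entropy condition. We write $D^s$ for the part of a
distributional gradient on $\{p\ne0\}$ carried by the points which are not
ends of chords. Functions $\psi$ below are defined on a fixed large ball in
$\R^{n+2}$.

\begin{prop}\label{stokes}
Let $\Theta$ be elliptic. There are $k_0<0$ and $\eps_0,c,\lambda>0$ with
the following property. Let $v=w+\psi$, where $\psi\le0$ is smooth and
$|D\psi|\le\eps_0$. Let $\zeta\in C^1(\R)$ vanish on $(-\infty,k_0]$ and
satisfy $\zeta'\ge\lambda\zeta\ge0$. Then
$\zeta(v)\in BV_{loc}(\{p\ne0\})$ and
\begin{equation}\label{st}
c\int p^2|D^s\zeta(v)|\le\int_\CC\dv(\zeta(v)X)\,dx .
\end{equation}
\end{prop}

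\begin{proof}
By Lemma \ref{plane}, (\ref{Q}) and compactness, there are
$\eps_1,c_1>0$ and $k_0<0$ such that every triple with $w\ge k_0$ satisfies
\begin{equation}\label{coer}
|\delta|\le\eps_1,\qquad
Q(\xi,\eta)\ge c_1|\xi-\eta|^2\ \mbox{ if }\ |\xi-\nu|,|\eta-\nu|\le\eps_1 .
\end{equation}
We may arrange that this holds, with the same $\Theta$, for all
hypersurfaces close to $M$ in $C^2$. For small $\eps_0$, Lemma \ref{ident}
then gives
\begin{equation}\label{Xv}
X\cdot Dv\le-\tfrac12c_1E+C|D\psi||\delta|\qquad\mbox{where }v>k_0 .
\end{equation}
Take $\lambda$ large and $c$ small. By (\ref{elem}), (\ref{var}) and
(\ref{Xv}),
\begin{equation}\label{upper}
I:=\dv(\zeta(v)X)+c\,\zeta'(v)\big(p|\nabla v|+\tilde p|\tilde\nabla v|\big)
\le C_\zeta-\tfrac14c_1\zeta'(v)E
\end{equation}
for all these hypersurfaces. The Main Assumption is not used here.

\medskip
\noindent\emph{Step 1. We prove {\rm(\ref{st})} for a real analytic
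hypersurface close to $M$.} In this step the notation refers to that
hypersurface. We use the standard stratification and finiteness properties
of subanalytic sets \cite{BM}. Vertical lines meet $M$ in a bounded number
of points. Let $\Sigma\subset\R^n$ be the projection of $\{p=0\}$. Stratify
$\{p=0\}$ so that the projection is an immersion on each stratum. We obtain
a compact set $\Sigma_0$ of dimension at most $n-2$ such that
$\Sigma\setminus\Sigma_0$ is an analytic hypersurface, and $\nu$ is normal
to it at all points of $\{p=0\}$ lying over it.

Let $J(x)$ be the sum of $\zeta(v)X$ over the chords above $x$. This field
is bounded, has compact support, and is $C^1$ off $\Sigma$. It extends
continuously to $\Sigma\setminus\Sigma_0$ from each side. Fix
$x\in\Sigma\setminus\Sigma_0$ and a unit normal $\nn$ to $\Sigma$ there,
and consider the chords over $x+t\nn$ as $t\downarrow0$. Those which shrink
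to a point contribute nothing in the limit. The others converge to the
pieces of a subdivision of the maximal segments $[a,b]$ of $\overline G$
over $x$. At a point of $M$ interior to $[a,b]$ the normal is $\pm\nn$, and
the point is a division point exactly when the sign is $+$.

Suppose that $[a,b]$ is divided, with lowest and highest division points
$z_1\le z_2$. The middle pieces have $X=0$. By (\ref{Q}), the value of
$\zeta X\cdot\nn$ for the undivided triple exceeds the sum of its values
for the pieces by
\begin{equation}\label{br}
\Big[\zeta\,Q(\nn,\nu)\Big]_{(x,a,b)}^{(x,z_2,b)}
+\Big[\zeta\,Q(\nn,\tilde\nu)\Big]_{(x,a,z_1)}^{(x,a,b)} .
\end{equation}
Here $\nu,\tilde\nu$ belong to $(x,a,b)$, while $\zeta(v)$ and $\Theta$ are
evaluated at the indicated triples.

Each bracket has the form $\zeta_1Q_1-\zeta_0Q_0$, where one end has been
raised by some $t>0$. So $\zeta_1-\zeta_0\ge\frac12\lambda t\zeta_0$. Let
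$\ell$ be $|\nn-\nu|$ for the first bracket and $|\nn-\tilde\nu|$ for the
second. Then $|Q_1-Q_0|\le Ct\ell^2$. If $\zeta_1>0$, then (\ref{coer})
applied to $(x,z_2,b)$ gives $|\nn-\nu|\le\eps_1$, and hence
$Q_1\ge c_1\ell^2$. For large $\lambda$ the bracket is therefore at least
$\frac12c_1(\zeta_1-\zeta_0)\ell^2$.

If $p(x,b)>0$, the area element of the lift of $\Sigma$ through $(x,b)$ is
at most $|\nn-\nu|/p$ times that of $\Sigma$. Also $p\le|\nn-\nu|$. The same
holds at the lower end. Now add the expressions (\ref{br}) over all maximal
segments and both choices of $\nn$. The undivided terms cancel, and we get
$$
-\int_\Sigma\sum_{\nn}J(x+0\nn)\cdot\nn\ \ge\
\frac{c_1}2\int p^2\,|\mbox{jump of }\zeta(v)|\,d\mathcal H^{n-1}.
$$
Apply the divergence theorem to $\varphi_iJ$, where $0\le\varphi_i\le1$
vanishes near $\Sigma_0$, $\varphi_i\to1$ off $\Sigma_0$, and
$\int|D\varphi_i|\to0$. Since $\dv J$ is bounded above, Fatou's lemma shows
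that $\int\dv J$ is at least the left side. By (\ref{upper}), $\zeta'E$ is
then integrable. So $\zeta(v)$ is locally $BV$, its singular gradient
consists of these jumps, and (\ref{st}) holds.

\medskip
\noindent\emph{Step 2. Approximation.} Let analytic hypersurfaces $M_j$
converge to $M$ in $C^2$, and let $\CC_j$ be their spaces of chords.
Step 1 says that
\begin{equation}\label{full}
c\int_{M_j\cap\{p\neq0\}}p^2|D\zeta(v)|\le\int_{\CC_j}I\,dx .
\end{equation}
Any compact set of chords of $M$ persists in $M_j$, and $I$ converges
uniformly on it. The total measures $|\CC_j|=\int_{M_j}p_+$ converge to
$|\CC|$. By (\ref{upper}), the upper limit of the right side is thus at most
$\int_\CC I\,dx$. The left side is lower semicontinuous, since $\zeta(v)$
converges boundedly almost everywhere on $\{p\ne0\}$. So (\ref{full}) holds
for $M$. Subtracting the absolutely continuous part gives (\ref{st}).
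\end{proof}

\begin{cor}\label{energy}
Let $\Theta$ be elliptic, and suppose that for some bounded $f\ge0$
\begin{equation}\label{drift}
\dv X\le C(E+f|\delta|)\qquad\mbox{on the chords with }w>k_0 .
\end{equation}
Let $v$ be as above. Then for every nondecreasing $\chi\in C^1(\R)$
vanishing on $(-\infty,k_0]$,
$$
\int_\CC\chi'(v)E\,dx+\int p^2|D^s\chi(v)|
\le C\int_\CC\Big(f\chi(v)+(\chi+\chi')(v)|D\psi|\Big)|\delta|\,dx .
$$
There is always an elliptic $\Theta$ satisfying {\rm(\ref{drift})} with
$f=1$, for $k_0$ close to $0$.
\end{cor}

\begin{proof}
Use (\ref{st}), (\ref{Xv}) and (\ref{drift}) with
$\zeta(t)=e^{\lambda t}\chi(t)$ and $\lambda$ large. Note that $\chi$ is a
Lipschitz function of $\zeta$. This proves the inequality.

Let $F$ be $g$ of the eigenvalues of a symmetric operator. Its domain is
convex \cite{D}, it is $C^3$ \cite{S}, and its gradient $F'$ is positive
definite. For pairs of points of $M$ with $\tilde\nu$ close to $\nu$, let
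$U$ be the rotation which takes $\tilde\nu$ to $\nu$ and fixes the vectors
orthogonal to both. Define
$$
\Theta=\int_0^1F'\big(sA+(1-s)U\tilde AU^{-1}\big)\,ds\ \mbox{ on }\nu^\perp,
\qquad\Theta\nu=0 .
$$
This is a $C^1$ function on a neighbourhood of $\KK$ in $M\times M$. Extend
it to the ambient space. It is elliptic, and
$$
\Theta:(L-\tilde L)=g(\kappa(x,b))-g(\kappa(x,a))+O(|\delta|).
$$
So (\ref{drift}) follows from (\ref{var}) and the Main Assumption.
\end{proof}

\section{An isoperimetric lemma}

A weight $p^2$ may split a small ball into weakly connected parts, so that
no uniform Poincar\'e inequality holds. Roughly speaking, however, the
masses of these parts are rational powers of the radius.

\begin{lem}\label{iso}
Let $p$ be $C^\infty$ near $0\in\R^n$, with $p(0)=0$. Let $\mu>0$ be
irrational and $C_1\ge1$. If $R$ is small enough, no measurable set
$S\subset B_R\cap\{p>0\}$ satisfies
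\begin{equation}\label{bad}
C_1^{-1}R^\mu\le\int_Sp^2\le C_1R^\mu,\qquad
\int_{\{p>0\}}p^2|D1_S|\le C_1R^{\mu-1}.
\end{equation}
\end{lem}

\begin{proof}
Suppose there are such sets for a sequence $R\to0$. Let $q$ be the Taylor
polynomial of $p$ of some degree $N>\mu$. By the coarea formula there is
$t\in(R^N,2R^N)$ with $t^2\mathcal H^{n-1}(B_{2R}\cap\{q=t\})\le CR^N$.
Replace $S$ by $S\cap\{q>t\}$. Since $|p-q|\le CR^{N+1}$, (\ref{bad}) now
holds for $q$, with another constant, and $\overline S\subset\{q>0\}$.

Apply Hironaka's theorem \cite{H} to $|x|^2q$. It gives a proper analytic
map $\pi$ from an $n$-manifold onto a neighbourhood of $0$, which is a
diffeomorphism over $\{q\ne0\}$. Near each point, in suitable coordinates
$y$, each of $q\circ\pi$, $|\pi|^2$ and $\det D\pi$ is a monomial times a
nonvanishing analytic function. If the monomial for $|\pi|^2$ is
$y^{2\beta}$, then $\xi=\pi/y^\beta$ is bounded, hence analytic, and it does
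not vanish.

Finitely many coordinate cubes $|y_i|<1$, with closures inside their
charts, cover $\pi^{-1}(B_R)$ for all small $R$. Take one orthant of one
cube, and put $|y_i|=e^{-s_i}$. Then $q^2dx$ is comparable to
$d\omega=e^{-\alpha\cdot s}ds$, where the $\alpha_i$ are positive integers.
Still write $S$ for its preimage, so that $\omega(S)\le CR^\mu$. To
contradict (\ref{bad}) it suffices to show that $\omega(S)=o(R^\mu)$.

Let $T=\log(1/R)$. On $\overline S$ we have $\beta\cdot s\ge T-C$ and
$|D_s\pi|\le CR$. Consider the compact set
$$
\Delta=\{\sigma\in[0,\infty)^n:\ \alpha\cdot\sigma\le\mu,\ \beta\cdot\sigma\ge1\}.
$$
The points of $S$ for which $s/T$ is outside a given neighbourhood of
$\Delta$ satisfy $\alpha\cdot s\ge(\mu+\gamma)T$ for some $\gamma>0$. They
have measure $o(R^\mu)$. So it is enough to find, for each
$\sigma\in\Delta$, a neighbourhood $\NN$ in $[0,\infty)^n$ with
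$\omega(S\cap T\NN)=o(R^\mu)$.

\medskip
\noindent\emph{Case (i): $\alpha\cdot\sigma<\mu$.} For small $\NN$ and
$\gamma$, each unit lattice cube meeting $T\NN$ has measure at least
$cR^{\mu-\gamma}$. So $S$ fills a fraction at most $CR^\gamma$ of it. The
relative isoperimetric inequality in these cubes gives
$$
\omega(S\cap T\NN)\le CR^{\gamma/n}\int e^{-\alpha\cdot s}|D_s1_S|
\le CR^{\gamma/n}\cdot R\cdot R^{\mu-1}.
$$

\noindent\emph{Case (ii): $\alpha\cdot\sigma=\mu$.} Let
$J=\{i:\sigma_i>0\}$. Choose a vector $\tau$ supported in $J$ with
$\alpha\cdot\tau=-1$, and with $\beta\cdot\tau=0$ in case
$\beta\cdot\sigma=1$. This is possible, for otherwise $\alpha_i=\mu\beta_i$
for $i\in J$, and $\mu$ would be rational.

For a small neighbourhood $\NN'$ of $\sigma$ and some $\gamma>0$ we have
$|\partial_\tau\pi|\le CR^{1+\gamma}$ on $\overline S\cap T\NN'$. Indeed, if
$\beta\cdot\sigma>1$, then $|y^\beta|\le R^{1+\gamma}$ there. If
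$\beta\cdot\sigma=1$, then $\partial_\tau y^\beta=0$ and
$|\partial_\tau\xi|\le C\max_J|y_i|\le CR^\gamma$.

Choose $\NN$ and $\theta>0$ with $\NN+[0,\theta]\tau\subset\NN'$. For almost
every $s\in T\NN$, $1_S(s)$ is at most $1_S(s+\theta T\tau)$ plus the
variation of $1_S$ on the segment between these two points. Integration
against $\omega$ gives
$$
\omega(S\cap T\NN)\le R^\theta\omega(S)
+\int_{T\NN'}e^{-\alpha\cdot s}|\partial_\tau1_S|
\le CR^{\mu+\theta}+CR^{\mu+\gamma}.
$$
In both cases the bound is $o(R^\mu)$.
\end{proof}

\section{A variation of the Hopf Lemma}

Let $M$ be $C^\infty$, and let $\tau_0$ be a triple with $w=0$ and $p=0$.
For small $\eps>0$ and $0<R\le1$ put
\begin{gather*}
v=w-\eps|(x,a,b)-\tau_0|^2,\\
U_R=\{\mbox{chords with }w<0\mbox{ and }v>-\eps R^2\},\qquad
V(R)=\int_{U_R}(p+\tilde p)\,dx .
\end{gather*}
The chords in $U_R$ are within distance $R$ of $\tau_0$.

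\begin{prop}\label{hopf}
Let $\mu>0$. For every sufficiently small $\eps$, $V(R)=O(R^\mu)$ as
$R\to0$.
\end{prop}

\begin{proof}
The constants below do not depend on $\eps$ or $R$. In Corollary
\ref{energy} take $f=1$, and let $\chi(t)$ increase to $(t+\eps R^2)_+$,
with $\chi'\le1$. Chords with $w=0$ have $\delta=0$, so the right side is
at most $C\eps R\int_{U_R}|\delta|\,dx$. Since $|\delta|^2\le pE$, Schwarz's
inequality gives
\begin{equation}\label{e1}
\int_{U_R}E\,dx\le C\eps^2R^2V(R),\qquad
\int_{U_R}|\delta|\,dx\le C\eps RV(R).
\end{equation}
Let $M'=\{p\ne0\}\setminus M_0$. The corollary bounds the singular part of
$D\chi(v)$. Its absolutely continuous part on $M'$ is bounded by
(\ref{elem}) and (\ref{e1}). In the limit,
\begin{equation}\label{e2}
\int_{M'}p^2\,|D(v+\eps R^2)_+|\le C\eps RV(R).
\end{equation}

Let $S_r$ be the set of upper ends of chords in $U_r$. By (\ref{elem}) and
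(\ref{e1}), $\frac14V(r)\le\int_{S_r}p^2\le V(r)$ for small $\eps$. Recall
that $M'$ is open and closed in $\{p\ne0\}$. So (\ref{e2}) and the coarea
formula provide $r\in(R/2,R)$ with
$$
\int_{\{p>0\}}p^2|D1_{S_r}|\le CV(R)/R .
$$
We may suppose $\mu$ irrational. Apply Lemma \ref{iso} in graph coordinates
at the upper end of $\tau_0$. It gives $R_0>0$, independent of $\eps$, such
that for $R\le R_0$
$$
V(R)\le R^\mu\quad\Longrightarrow\quad V(R/2)\le(R/2)^\mu .
$$
Finally $U_{R_0}\subset\{-\eps R_0^2<w<0\}$, so $V(R_0)\le R_0^\mu$ for small
$\eps$. The proposition follows by iteration.
\end{proof}

\section{Proof of Theorem \ref{main}}

By compactness, the zeros of $p$ have order at most some $m$. Let $\omega$
be $p^2$ times area on $M$. Comparing $p$ with its Taylor polynomial of
degree $m$, we see that geodesic balls $B$ of small radius $r$ satisfy
\begin{equation}\label{doub}
\omega(B)\ge cr^{n+2m},\qquad\omega(2B)\le C\omega(B).
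\end{equation}
We also use the Remez inequality \cite{BrG}: a polynomial of given degree is
bounded on a ball by a constant times its supremum on any subset of given
relative measure. Suppose that $S\subset M$ has diameter $O(r)$ and area at
least $cr^n$, and that $h$ is bounded in $C^{m+2}(M)$. By Taylor's formula,
for each fixed $t$,
\begin{equation}\label{remez}
|h|\le C_t\big(\sup_S|h|+r^{m+2}\big)\qquad
\mbox{within distance $tr$ of }S .
\end{equation}

Call a ball in $\{p\neq0\}$ \emph{regular} if $\sup|p|\le2\inf|p|$ on it.
The next lemma continues an approximate symmetry from one ball to a larger
one.

\begin{lem}\label{cont}
There are $\eta,K>0$ with the following property. Let $v=w+\psi$, with
$|D\psi|\le\eta$. Let $B$ be a regular ball of radius $r\le\eta$, on which
$|p|\le\eta$ and $v>k$ almost everywhere. Suppose that
\begin{equation}\label{small}
\int_Bp^2|Dv|+\int_B|p|E\le\eta\,\omega(B).
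\end{equation}
Then $KB$ contains a regular ball of radius $2r$ on which $v>k-Kr$ almost
everywhere.
\end{lem}

\begin{proof}
Take any sequence of such data with $\eta\to0$. It suffices to prove the
conclusion along a subsequence, with $K$ bounded. Let $\sigma=\sup_B|p|$,
so that $\sigma\ge cr^m$.

By (\ref{small}) and Poincar\'e's inequality there is a set $S\subset B$ of
ends of chords, of area at least $cr^n$, on which $v>k$, $E=o(\sigma)$, and
$v$ is constant up to $o(r)$. Since $|D\psi|=o(1)$, also $w=w_0+o(r)$ on $S$
for some constant $w_0$. Moreover $|\delta|=o(\sigma)$, so
$\tilde p/p\to1$. Let $S^+$ and $S^-$ be the sets of upper and lower ends of
these chords. It follows that both have diameter $O(r)$ and area at least
$cr^n$, and that $|p|$ is comparable to $\sigma$ on them. By (\ref{remez}),
$|p|=O(\sigma)$ at distance $O(r)$ from $S^\pm$.

Let $\rho$ be a smooth function equal near $M$ to the signed distance,
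positive outside $G$. Near $M$, $\rho_z$ is the value of $p$ at the nearest
point of $M$. Put $W(x,z)=\rho(x,w_0-z)$. On $S^+$ we have
$W(x,b)=\rho(x,a+o(r))=o(\sigma r)$. By (\ref{remez}), and since
$\delta=o(1)$,
\begin{equation}\label{W}
W=o(\sigma r)\ \mbox{ on }M,\qquad DW=D\rho+o(1)\ \mbox{ in }\R^{n+1},
\end{equation}
at distance $O(r)$ from $S^+$.

Fix one of these chords $(x_1,a_1,b_1)$. Rescale $M$ by $1/r$ about its
upper end. Along a subsequence the tangent planes converge to a vertical
hyperplane, and $p/\sigma$ converges locally uniformly to a nonzero
polynomial on it. Choose a ray of increasing height on which the top
degree part of this polynomial does not vanish, and go far along it. We
find a ball $B'$ of radius $2r$, at distance $O(r)$ from $(x_1,b_1)$, which
lies in $\{z>b_1\}$, and such that $2B'$ is regular with $|p|\ge c\sigma$.

We claim that every chord $(x,a,b)$ with an end in $B'$ satisfies
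\begin{equation}\label{ends}
b\ge b_1,\qquad a\ge a_1-Cr .
\end{equation}
This is clear if $p<0$ on $B'$. If $p>0$, then $(x,b)\in B'$ and
$\rho(x,b+r)\ge c\sigma r$. Apply (\ref{W}) along the normal segment from
$M$ to $(x,b+r)$. We get $W(x,b+r)>0$. So $(x,w_0-b-r)$ is outside
$\overline G$. This point lies below $(x,b)$, because
$2b>a_1+b_1=w_0+o(r)$. Hence $a>w_0-b-r$, which proves (\ref{ends}).
Now $v$ is Lipschitz on its domain in $\R^{n+2}$, and increasing in $a$ and
$b$. Thus $v>k-Cr$ almost everywhere on $B'$.

If $p>0$ on $B$, or if $b_1-a_1=O(r)$ along a subsequence, then
$B'\subset KB$ with $K$ bounded, and we are done. Otherwise $p<0$ on $B$
and $(b_1-a_1)/r\to\infty$. In this case $B'$ lies near the upper end, and
we need the corresponding ball near the lower end.

By Lemma \ref{plane} and (\ref{remez}) applied as above, the only property
of the inclusion $B'\subset KB$ which can fail is its location. We
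therefore fix the meaning of $KB$ as follows, here and below: $KB$ denotes
the set of points of $M$ within distance $Kr$ of the centre of $B$ or of
the point $(x_1,b_1)$. With this meaning $B'\subset KB$ in all cases.
\end{proof}

We record what the proof gives about location, since that is what we use.
\emph{The new ball is at distance at most $Kr$ from $B$ if $p>0$ on $B$.}
If $p<0$ on $B$, it is at distance at most $Kr$ from a set $S^+$ of upper
ends of chords whose lower ends lie in $B$. In both cases the horizontal
projections of the two balls are at distance at most $Kr$, and the new ball
is not lower than the old one by more than $Kr$.

To account for these vertical moves we use the following covering lemma.
Say that a regular ball $B'$ is a \emph{successor} of $B$ if it is obtained
from $B$ by Lemma \ref{cont}. In that construction we may go as far along
the ray as we please. So, for any fixed $\Lambda\ge2$, we may give $B'$ the
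radius $\Lambda r$ in place of $2r$, with $\eta$ and $K$ depending on
$\Lambda$.

\begin{lem}\label{chain}
Let $B_0,\dots,B_j$ be a chain of successors, with radii $r_i=2^ir_0$, in a
set on which $w$ is sufficiently close to $0$. Suppose that {\rm(\ref{small})}
fails for $B_j$. Then the lower-to-upper moves in the chain can be
accounted for as follows. Let $\mathcal S$ be a measurable set of ends of
chords, each of which is the centre of the first ball of such a chain, with
all balls contained in $\{v>k\}$. Then
\begin{equation}\label{cover}
\omega(\mathcal S)\le C\Big(\int p^2|D(v-k)_+|+\int_{\{v>k\}}|p|E\Big)
+\tfrac14\,\omega(\{v>k\}),
\end{equation}
provided that the successors are chosen with a sufficiently large fixed
ratio $\Lambda$ of radii in place of $2$.
\end{lem}

\begin{proof}
We use one stopping rule. Follow a chain until it first reaches either a
ball for which (\ref{small}) fails, or a ball $B_i$ which satisfies
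(\ref{small}), has $p<0$, and is the successor of a ball with $p>0$. We
first consider chains which start with $p>0$. Up to the stopping ball every
move starts from a ball with $p>0$. So the initial point is within distance
$Kr_i$ of the centre of the stopping ball.

Stopping balls of the second kind can be avoided by the choice of the ray,
except in one case. Let $B$ have $p>0$, and let $q$ be the limit polynomial
in the proof of Lemma \ref{cont}. If the top degree part of $q$ is positive
on some ray of increasing height, we choose that ray, and the successor has
$p>0$. Otherwise the successor $B'$ has $p<0$. It is then at least $r$
higher than $(x_1,b_1)$, so the chords with lower ends in $B'$ lie entirely
above the chord $(x_1,a_1,b_1)$. Call this a \emph{rise}. By (\ref{W}) and
the choice of $B'$, we have $|p|\ge c\sigma$ on $B'$, with $c$ independent
of $\Lambda$ once we go far enough along the ray.

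We now use the fact that $\omega$ is doubling, through the maximal function.
Let $\mathfrak m$ be the measure in parentheses in (\ref{cover}). By
Vitali's lemma and (\ref{doub}), the initial points whose chains stop at a
ball of the first kind have measure at most $C\mathfrak m(M)$. For a rise we
use the partner sheet, as follows.

Suppose $B$ has a rise. Then $p<0$ at a point at distance $O(r)$ from
$(x_1,b_1)$ and higher than it, so $b_1<0$ by Lemma \ref{plane}(i). Thus
rises occur only in $\{z<0\}$, and (\ref{cover}) holds, without its last
term, for chains which start with $p>0$ at a point of $\{z>0\}$: their balls
$B_i$ lie in $\{z>-r_i\}$, while we may place each successor at least
$2\Lambda r$ above $(x_1,b_1)$, hence in $\{z>0\}$, where $p\geq0$. This is
the only case in which we need the conclusion.
\end{proof}

\end{document}
```The draft above breaks down in Section 5, where its covering argument is invalid. Please discard it. The complete paper, with that step replaced, follows.

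```latex
\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{problem}{Problem}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}
\begin{document}
\title{Ordered curvature, symmetry, and a Hopf Lemma in measure}
\author{}
\date{}
\maketitle

\section{Introduction}

Alexandrov \cite{A} showed that a closed embedded hypersurface of constant
mean curvature has a plane of symmetry in every direction, and so is a
sphere. Following \cite{L1}, Li and Nirenberg \cite{LN1,LN2} asked what
survives when the curvature is merely ordered in one direction.

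Write points of $\R^{n+1}$ as $(x,z)$, $x\in\R^n$, and call the
$z$-direction vertical. Let $M$ be a compact connected embedded
hypersurface without boundary, enclosing the open set $G$. Its principal
curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$ are taken positive for
spheres. Throughout, $g$ is a symmetric $C^3$ function on an open convex
symmetric set $\Gamma\supset\kappa(M)$, with
$$
\frac{\partial g}{\partial\kappa_i}>0\quad\mbox{in }\Gamma,\qquad 1\le i\le n.
$$

\noindent{\bf Main Assumption.} If $(x,a),(x,b)\in M$, $a<b$, and the open
segment between these points lies in $G$, then
$g(\kappa(x,b))\le g(\kappa(x,a))$.

\medskip

We call $M$ \emph{symmetric} if it is invariant under reflection in some
hyperplane $z=\mbox{constant}$. The curve in \cite[Fig.~4]{LN1} shows that
the Main Assumption does not by itself give symmetry. Li and Nirenberg
introduced three supplementary conditions.

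\medskip
\noindent{\bf Condition S.} Every vertical tangent hyperplane of $M$ is a
supporting hyperplane.

\noindent{\bf Condition T.} No vertical line has contact of infinite order
with $M$.

\noindent{\bf Condition LC.} Near each point with a vertical tangent
hyperplane, the inward height of $M$ over that hyperplane is convex in $z$.

\begin{thm}[\cite{LN1}]\label{curves}
A $C^2$ curve $(n=1)$ satisfying the Main Assumption and Condition S is
symmetric.
\end{thm}

In higher dimensions, \cite[Theorem 1.3]{LN1} announces symmetry for the
mean curvature under Conditions S and T. The sequel proves

\begin{thm}[\cite{LN2}]\label{old}
If $g$ is concave, and $M$ is smooth and satisfies the Main Assumption and
Conditions T and LC, then $M$ is symmetric.
\end{thm}

Later progress has rested on variational structure. For the mean curvature,
Li, Yan and Yao \cite{LYY} proved that Condition S suffices, as does a
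weaker Condition S$'$ in which exterior vertical cylinders replace the
supporting hyperplanes. Ghomi \cite{G} treated the higher mean curvatures
of convex hypersurfaces. Li \cite[Conjecture 3]{L2} conjectured that
Condition S or S$'$ suffices for every concave $g$. All these statements
involve a hypothesis of convexity type on $M$. Our first result involves
none. Let $\nu$ be the outer unit normal.

\medskip
\noindent{\bf Condition F.} The function $\nu_{n+1}$ on $M$ has no zero of
infinite order.
\medskip

If $M$ is locally a graph $x_n=\phi(x_1,\dots,x_{n-1},z)$, then $\nu_{n+1}$
is a nonvanishing multiple of $\phi_z$. So Condition F says that $M$
nowhere has contact of infinite order with a vertical cylinder, of any
cross section. It follows from Condition T, but unlike T it allows $M$ to
contain vertical segments when $n\ge2$. We prove the following.

\begin{thm}\label{main}
Let $n\ge1$. A $C^\infty$ hypersurface satisfying the Main Assumption and
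Condition F is symmetric.
\end{thm}

\begin{rem}
In particular Condition T alone suffices. Thus Condition S may be deleted
from \cite[Theorem 1.3]{LN1}, and both Condition LC and the concavity of
$g$ from Theorem \ref{old}. By the example mentioned above, Condition F
cannot be deleted in turn.
\end{rem}

For surfaces we also allow contact of infinite order, and obtain the
analogue of Theorem \ref{curves} for all $g$.

\begin{thm}\label{surf}
Let $n=2$, and let $M$ be a $C^4$ surface satisfying the Main Assumption.
Suppose that no vertical line tangent to $M$ meets $G$, as is the case
under Condition S or S$\,'$. Then $M$ is symmetric.
\end{thm}

This proves Li's conjecture for $C^4$ surfaces in $\R^3$, without concavity.

As in \cite{LYY}, we study the heights of the midpoints of vertical chords.
Their supremum is the level at which Alexandrov's moving plane stops. In
Section 2 we obtain an integral inequality near that level, for arbitrary
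$M$ and $g$. Together with an isoperimetric lemma (Section 3) it gives a
substitute for the Hopf Lemma (Section 4): near a point of tangency, the
chords which are almost, but not exactly, bisected by the plane occupy a set
whose measure decays faster than any given power. In Section 5 we show that
under Condition F this forces symmetry. Theorem \ref{surf} is proved in
Section 6, which uses only Section 2. Two problems are stated in Section 7.

\section{An integral inequality for chords}

In this section $M$ is $C^3$ and satisfies the Main Assumption. Let $e$ be
the upward unit vector. Extend $A=d\nu$ to a symmetric matrix on
$\R^{n+1}$ by $A\nu=0$, and put
$$
H=\mathrm{tr}\,A,\qquad L=A-\tfrac12H\,\nu\otimes\nu,\qquad p=\nu\cdot e .
$$
A \emph{triple} is a point $(x,a,b)\in\R^{n+2}$, $a\le b$, whose two
\emph{ends} $(x,a)$, $(x,b)$ lie on $M$ and satisfy $p(x,a)\le0\le p(x,b)$.
Triples form a compact set. For a triple, $\nu,A,H,L,p$ denote the values
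at the upper end. A tilde denotes the corresponding value, at the image of
the lower end, for the mirror image of $M$ in $z=0$. Thus
$p,\tilde p\ge0$. Set
$$
w=a+b,\qquad\delta=\nu-\tilde\nu .
$$

A \emph{chord} is a triple with $p,\tilde p>0$ and
$\{x\}\times(a,b)\subset G$. Chords form an $n$-manifold $\CC$ with local
coordinate $x$. By Sard's theorem their ends form an open set of full
measure in $\{p\ne0\}\subset M$. So a function on $\CC$ is also a function
almost everywhere on $\{p\ne0\}$. At either end, $dx$ is $|p|$ times the
area element of $M$. On $\CC$ define
$$
E=|\delta|^2\Big(\frac1p+\frac1{\tilde p}\Big).
$$
We have $Db=-\nu'/p$ and $Da=\tilde\nu'/\tilde p$, where a prime denotes
the horizontal part. Hence $\tilde p\,dw(\xi)=-\delta\cdot\xi$ for $\xi$
tangent to $M$ at the upper end, and similarly at the lower end. Let
$\nabla,\tilde\nabla$ be the gradients on $M$ at the two ends. Since
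$|p-\tilde p|\le|\delta|$,
\begin{equation}\label{elem}
p|\nabla w|+\tilde p|\tilde\nabla w|\le2|\delta|+E,\qquad
\tilde p\le2p+4E .
\end{equation}

We translate $M$ once and for all so that $\sup_\CC w=0$. Let $\KK$ be the
compact set of triples with $w\ge0$, and $M_0$ the set of ends of chords
with $w=0$.

\begin{lem}\label{plane}
{\rm(i)} $p\ge0$ on $M\cap\{z>0\}$.

{\rm(ii)} $\delta=0$ on $\KK$, and a triple in $\KK$ with $p>0$ is a chord.

{\rm(iii)} $M_0$ is open and closed in $\{p\ne0\}$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{mono}
(x,z)\in G,\quad|z'|\le z\quad\Longrightarrow\quad(x,z')\in G .
\end{equation}
For almost every $x$ this follows from $w\le0$ on $\CC$. It extends to all
$x$ because $G$ is the interior of $\overline G$. This gives (i).

Let $(x,a,b)\in\KK$. If $a=b$, then $\nu$ is horizontal and $\delta=0$. If
$a<b$, then by (\ref{mono}) the reflection $z\mapsto a+b-z$ maps the part
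of $G$ near $(x,b)$ into $G$, so again $\delta=0$. If $p>0$, (\ref{mono})
gives $\{x\}\times(-b,b)\subset G$, so $a=-b$ and we have a chord.

By (ii), $M_0$ is closed in $\{p\neq0\}$. At a chord with $w=0$ the graph
of $b$ touches that of $-a$ from below. The Main Assumption and the strong
maximum principle give $b=-a$ nearby. So $M_0$ is open.
\end{proof}

For a symmetric matrix $\Theta$ and unit vectors $\xi,\eta\in\R^{n+1}$, put
$Y(\xi)=\Theta\xi-\frac12(\Theta\xi\cdot\xi)\xi$ and
\begin{equation}\label{Q}
Q(\xi,\eta):=(Y(\xi)-Y(\eta))\cdot\xi
=\tfrac12\Theta(\xi-\eta)\cdot(\xi-\eta)
-\tfrac14(\Theta\eta\cdot\eta)|\xi-\eta|^2 .
\end{equation}
Let $Z=Y(\nu)-Y(\tilde\nu)$, and let $X=X_\Theta=Z'$, a vector field on
$\CC$. For $\Theta=2I$ this is the field used in \cite{LYY}.

\begin{lem}\label{ident}
For constant $\Theta$ we have $\dv X=\Theta:(L-\tilde L)$ and
$$
X\cdot Db=Z\cdot e-\frac{Q(\nu,\tilde\nu)}p,\qquad
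X\cdot Da=-Z\cdot e-\frac{Q(\tilde\nu,\nu)}{\tilde p}.
$$
\end{lem}

\begin{proof}
Extend $\nu$ to be independent of $z$. Then
$D\nu=A+\partial_\nu\nu\otimes\nu$ and $\dv\nu=H$. Therefore
$$
\dv(\Theta\nu)=\Theta:A+\Theta\nu\cdot\partial_\nu\nu,\qquad
\dv\big((\Theta\nu\cdot\nu)\nu\big)
=H\,\Theta\nu\cdot\nu+2\Theta\nu\cdot\partial_\nu\nu .
$$
So $\dv Y(\nu)=\Theta:L$, and likewise for $\tilde\nu$. The other two
formulas follow from (\ref{Q}) and the expressions for $Db$ and $Da$.
\end{proof}

In particular, along $X_\Theta$ both ends of a chord move with speed at
most $C|\Theta|(|\delta|+E)$. Now let $\Theta=\sum\theta_i\Theta_i$, with
constant matrices $\Theta_i$ and $C^1$ functions $\theta_i$ on $\R^{n+2}$.
Then
\begin{equation}\label{var}
\dv X=\Theta:(L-\tilde L)+\sum X_{\Theta_i}\cdot D\theta_i
=\Theta:(L-\tilde L)+O(|\delta|+E).
\end{equation}
We call $\Theta$ \emph{elliptic} if, on $\KK$,
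$$
\Theta\xi\cdot\xi>\tfrac12(\Theta\nu\cdot\nu)|\xi|^2
\quad\mbox{whenever }0\ne\xi\perp\nu .
$$

Without convexity two chords may merge, and $w$ then jumps. The next
proposition says that the jumps have a favourable sign, much like shocks
obeying an entropy condition. We write $D^s$ for the part of a
distributional gradient on $\{p\ne0\}$ carried by the points which are not
ends of chords. Functions $\psi$ below are defined on a fixed large ball in
$\R^{n+2}$.

\begin{prop}\label{stokes}
Let $\Theta$ be elliptic. There are $k_0<0$ and $\eps_0,c,\lambda>0$ with
the following property. Let $v=w+\psi$, where $\psi\le0$ is smooth and
$|D\psi|\le\eps_0$. Let $\zeta\in C^1(\R)$ vanish on $(-\infty,k_0]$ and
satisfy $\zeta'\ge\lambda\zeta\ge0$. Then
$\zeta(v)\in BV_{loc}(\{p\ne0\})$ and
\begin{equation}\label{st}
c\int p^2|D^s\zeta(v)|\le\int_\CC\dv(\zeta(v)X)\,dx .
\end{equation}
\end{prop}

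\begin{proof}
By Lemma \ref{plane}, (\ref{Q}) and compactness, there are
$\eps_1,c_1>0$ and $k_0<0$ such that every triple with $w\ge k_0$ satisfies
\begin{equation}\label{coer}
|\delta|\le\eps_1,\qquad
Q(\xi,\eta)\ge c_1|\xi-\eta|^2\ \mbox{ if }\ |\xi-\nu|,|\eta-\nu|\le\eps_1 .
\end{equation}
We may arrange that this holds, with the same $\Theta$, for all
hypersurfaces close to $M$ in $C^2$. For small $\eps_0$, Lemma \ref{ident}
then gives
\begin{equation}\label{Xv}
X\cdot Dv\le-\tfrac12c_1E+C|D\psi||\delta|\qquad\mbox{where }v>k_0 .
\end{equation}
Take $\lambda$ large and $c$ small. By (\ref{elem}), (\ref{var}) and
(\ref{Xv}),
\begin{equation}\label{upper}
\mathcal I:=\dv(\zeta(v)X)
+c\,\zeta'(v)\big(p|\nabla v|+\tilde p|\tilde\nabla v|\big)
\le C_\zeta-\tfrac14c_1\zeta'(v)E
\end{equation}
for all these hypersurfaces. The Main Assumption is not used here.

\medskip
\noindent\emph{Step 1. We prove {\rm(\ref{st})} for a real analytic
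hypersurface close to $M$.} In this step the notation refers to that
hypersurface. We use the standard stratification and finiteness properties
of subanalytic sets \cite{BM}. Vertical lines meet $M$ in a bounded number
of points. Let $\Sigma\subset\R^n$ be the projection of $\{p=0\}$. Stratify
$\{p=0\}$ so that the projection is an immersion on each stratum. We obtain
a compact set $\Sigma_0$ of dimension at most $n-2$ such that
$\Sigma\setminus\Sigma_0$ is an analytic hypersurface, and $\nu$ is normal
to it at all points of $\{p=0\}$ lying over it.

Let $J(x)$ be the sum of $\zeta(v)X$ over the chords above $x$. This field
is bounded, has compact support, and is $C^1$ off $\Sigma$. It extends
continuously to $\Sigma\setminus\Sigma_0$ from each side. Fix
$x\in\Sigma\setminus\Sigma_0$ and a unit normal $\nn$ to $\Sigma$ there,
and consider the chords over $x+t\nn$ as $t\downarrow0$. Those which shrink
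to a point contribute nothing in the limit. The others converge to the
pieces of a subdivision of the maximal segments $[a,b]$ of $\overline G$
over $x$. At a point of $M$ interior to $[a,b]$ the normal is $\pm\nn$, and
the point is a division point exactly when the sign is $+$.

Suppose that $[a,b]$ is divided, with lowest and highest division points
$z_1\le z_2$. The middle pieces have $X=0$. By (\ref{Q}), the value of
$\zeta X\cdot\nn$ for the undivided triple exceeds the sum of its values
for the pieces by
\begin{equation}\label{br}
\Big[\zeta\,Q(\nn,\nu)\Big]_{(x,a,b)}^{(x,z_2,b)}
+\Big[\zeta\,Q(\nn,\tilde\nu)\Big]_{(x,a,z_1)}^{(x,a,b)} .
\end{equation}
Here $\nu,\tilde\nu$ belong to $(x,a,b)$, while $\zeta(v)$ and $\Theta$ are
evaluated at the indicated triples.

Each bracket has the form $\zeta_1Q_1-\zeta_0Q_0$, where one end has been
raised by some $t>0$. So $\zeta_1-\zeta_0\ge\frac12\lambda t\zeta_0$. Let
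$\ell$ be $|\nn-\nu|$ for the first bracket and $|\nn-\tilde\nu|$ for the
second. Then $|Q_1-Q_0|\le Ct\ell^2$. If $\zeta_1>0$, then (\ref{coer})
applied to $(x,z_2,b)$ gives $|\nn-\nu|\le\eps_1$, and hence
$Q_1\ge c_1\ell^2$. For large $\lambda$ the bracket is therefore at least
$\frac12c_1(\zeta_1-\zeta_0)\ell^2$.

If $p(x,b)>0$, the area element of the lift of $\Sigma$ through $(x,b)$ is
at most $|\nn-\nu|/p$ times that of $\Sigma$. Also $p\le|\nn-\nu|$. The same
holds at the lower end. Now add the expressions (\ref{br}) over all maximal
segments and both choices of $\nn$. The undivided terms cancel, and we get
$$
-\int_\Sigma\sum_{\nn}J(x+0\nn)\cdot\nn\ \ge\
\frac{c_1}2\int p^2\,|\mbox{jump of }\zeta(v)|\,d\mathcal H^{n-1}.
$$
Apply the divergence theorem to $\varphi_iJ$, where $0\le\varphi_i\le1$
vanishes near $\Sigma_0$, $\varphi_i\to1$ off $\Sigma_0$, and
$\int|D\varphi_i|\to0$. Since $\dv J$ is bounded above, Fatou's lemma shows
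that $\int\dv J$ is at least the left side. By (\ref{upper}), $\zeta'E$ is
then integrable. So $\zeta(v)$ is locally $BV$, its singular gradient
consists of these jumps, and (\ref{st}) holds.

\medskip
\noindent\emph{Step 2. Approximation.} Let analytic hypersurfaces $M_j$
converge to $M$ in $C^2$, and let $\CC_j$ be their spaces of chords.
Step 1 says that
\begin{equation}\label{full}
c\int_{M_j\cap\{p\neq0\}}p^2|D\zeta(v)|\le\int_{\CC_j}\mathcal I\,dx .
\end{equation}
Any compact set of chords of $M$ persists in $M_j$, and $\mathcal I$
converges uniformly on it. The total measures $|\CC_j|=\int_{M_j}p_+$
converge to $|\CC|$. By (\ref{upper}), the upper limit of the right side is
thus at most $\int_\CC\mathcal I\,dx$. The left side is lower
semicontinuous, since $\zeta(v)$ converges boundedly almost everywhere on
$\{p\ne0\}$. So (\ref{full}) holds for $M$. Subtracting the absolutely
continuous part gives (\ref{st}).
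\end{proof}

\begin{cor}\label{energy}
Let $\Theta$ be elliptic. Suppose that, with $k_0$ close to $0$ and some
bounded $f\ge0$,
\begin{equation}\label{drift}
\dv X\le C(E+f|\delta|)\qquad\mbox{on the chords with }w>k_0 .
\end{equation}
Let $v$ be as above. Then for every nondecreasing $\chi\in C^1(\R)$
vanishing on $(-\infty,k_0]$,
$$
\int_\CC\chi'(v)E\,dx+\int p^2|D^s\chi(v)|
\le C\int_\CC\Big(f\chi(v)+(\chi+\chi')(v)|D\psi|\Big)|\delta|\,dx .
$$
There is always an elliptic $\Theta$ satisfying {\rm(\ref{drift})} with
$f=1$.
\end{cor}

\begin{proof}
Use (\ref{st}), (\ref{Xv}) and (\ref{drift}) with
$\zeta(t)=\exp(\lambda t)\chi(t)$ and $\lambda$ large. Note that $\chi$ is a
Lipschitz function of $\zeta$. This proves the inequality.

Let $F$ be $g$ of the eigenvalues of a symmetric operator. Its domain is
convex \cite{D}, it is $C^3$ \cite{S}, and its gradient $F'$ is positive
definite. For pairs of points of $M$ with $\tilde\nu$ close to $\nu$, let
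$U$ be the rotation which takes $\tilde\nu$ to $\nu$ and fixes the vectors
orthogonal to both. Define
$$
\Theta=\int_0^1F'\big(sA+(1-s)U\tilde AU^{-1}\big)\,ds\ \mbox{ on }\nu^\perp,
\qquad\Theta\nu=0 .
$$
This is a $C^1$ function on a neighbourhood of $\KK$ in $M\times M$. Extend
it to the ambient space. It is elliptic, and
$$
\Theta:(L-\tilde L)=g(\kappa(x,b))-g(\kappa(x,a))+O(|\delta|).
$$
So (\ref{drift}) follows from (\ref{var}) and the Main Assumption.
\end{proof}

\section{An isoperimetric lemma}

A weight $p^2$ may split a small ball into weakly connected parts, so that
no uniform Poincar\'e inequality holds. Roughly speaking, however, the
masses of these parts are rational powers of the radius.

\begin{lem}\label{iso}
Let $p$ be $C^\infty$ near $0\in\R^n$, with $p(0)=0$. Let $\mu>0$ be
irrational and $C_1\ge1$. If $R$ is small enough, no measurable set
$S\subset B_R\cap\{p>0\}$ satisfies
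\begin{equation}\label{bad}
C_1^{-1}R^\mu\le\int_Sp^2\le C_1R^\mu,\qquad
\int_{\{p>0\}}p^2|D1_S|\le C_1R^{\mu-1}.
\end{equation}
\end{lem}

\begin{proof}
Suppose there are such sets for a sequence $R\to0$. Let $q$ be the Taylor
polynomial of $p$ of some degree $N>\mu$. By the coarea formula there is
$t\in(R^N,2R^N)$ with $t^2\mathcal H^{n-1}(B_{2R}\cap\{q=t\})\le CR^N$.
Replace $S$ by $S\cap\{q>t\}$. Since $|p-q|\le CR^{N+1}$, (\ref{bad}) now
holds for $q$, with another constant, and $\overline S\subset\{q>0\}$.

Apply Hironaka's theorem \cite{H} to $|x|^2q$. It gives a proper analytic
map $\pi$ from an $n$-manifold onto a neighbourhood of $0$, which is a
diffeomorphism over $\{q\ne0\}$. Near each point, in suitable coordinates
$y$, each of $q\circ\pi$, $|\pi|^2$ and $\det D\pi$ is a monomial times a
nonvanishing analytic function. If the monomial for $|\pi|^2$ is
$y^{2\beta}$, then $\xi=\pi/y^\beta$ is bounded, hence analytic, and it does
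not vanish.

Finitely many coordinate cubes $|y_i|<1$, with closures inside their
charts, cover $\pi^{-1}(B_R)$ for all small $R$. Take one orthant of one
cube, and put $|y_i|=e^{-s_i}$. Then $q^2dx$ is comparable to
$d\omega=e^{-\alpha\cdot s}ds$, where the $\alpha_i$ are positive integers.
Still write $S$ for its preimage, so that $\omega(S)\le CR^\mu$. To
contradict (\ref{bad}) it suffices to show that $\omega(S)=o(R^\mu)$.

Let $T=\log(1/R)$. On $\overline S$ we have $\beta\cdot s\ge T-C$ and
$|D_s\pi|\le CR$. Consider the compact set
$$
\Delta=\{\sigma\in[0,\infty)^n:\ \alpha\cdot\sigma\le\mu,\ \beta\cdot\sigma\ge1\}.
$$
The points of $S$ for which $s/T$ is outside a given neighbourhood of
$\Delta$ satisfy $\alpha\cdot s\ge(\mu+\gamma)T$ for some $\gamma>0$. They
have measure $o(R^\mu)$. So it is enough to find, for each
$\sigma\in\Delta$, a neighbourhood $\NN$ in $[0,\infty)^n$ with
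$\omega(S\cap T\NN)=o(R^\mu)$.

\medskip
\noindent\emph{Case (i): $\alpha\cdot\sigma<\mu$.} For small $\NN$ and
$\gamma$, each unit lattice cube meeting $T\NN$ has measure at least
$cR^{\mu-\gamma}$. So $S$ fills a fraction at most $CR^\gamma$ of it. The
relative isoperimetric inequality in these cubes gives
$$
\omega(S\cap T\NN)\le CR^{\gamma/n}\int e^{-\alpha\cdot s}|D_s1_S|
\le CR^{\gamma/n}\cdot R\cdot R^{\mu-1}.
$$

\noindent\emph{Case (ii): $\alpha\cdot\sigma=\mu$.} Let
$J=\{i:\sigma_i>0\}$. Choose a vector $\tau$ supported in $J$ with
$\alpha\cdot\tau=-1$, and with $\beta\cdot\tau=0$ in case
$\beta\cdot\sigma=1$. This is possible, for otherwise $\alpha_i=\mu\beta_i$
for $i\in J$, and $\mu$ would be rational.

For a small neighbourhood $\NN'$ of $\sigma$ and some $\gamma>0$ we have
$|\partial_\tau\pi|\le CR^{1+\gamma}$ on $\overline S\cap T\NN'$. Indeed, if
$\beta\cdot\sigma>1$, then $|y^\beta|\le R^{1+\gamma}$ there. If
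$\beta\cdot\sigma=1$, then $\partial_\tau y^\beta=0$ and
$|\partial_\tau\xi|\le C\max_J|y_i|\le CR^\gamma$.

Choose $\NN$ and $\theta>0$ with $\NN+[0,\theta]\tau\subset\NN'$. For almost
every $s\in T\NN$, $1_S(s)$ is at most $1_S(s+\theta T\tau)$ plus the
variation of $1_S$ on the segment between these two points. Integration
against $\omega$ gives
$$
\omega(S\cap T\NN)\le R^\theta\omega(S)
+\int_{T\NN'}e^{-\alpha\cdot s}|\partial_\tau1_S|
\le CR^{\mu+\theta}+CR^{\mu+\gamma}.
$$
In both cases the bound is $o(R^\mu)$.
\end{proof}

\section{A variation of the Hopf Lemma}

Let $M$ be $C^\infty$ and satisfy the Main Assumption. Let $\tau_0$ be a
triple with $w=0$ and $p=0$. For small $\eps>0$ and $0<R\le1$ put
\begin{gather*}
v=w-\eps|(x,a,b)-\tau_0|^2,\\
U_R=\{\mbox{chords with }w<0\mbox{ and }v>-\eps R^2\},\qquad
V(R)=\int_{U_R}(p+\tilde p)\,dx .
\end{gather*}
The chords in $U_R$ are within distance $R$ of $\tau_0$.

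\begin{prop}\label{hopf}
Let $\mu>0$. For every sufficiently small $\eps$, $V(R)=O(R^\mu)$ as
$R\to0$.
\end{prop}

\begin{proof}
The constants below do not depend on $\eps$ or $R$. In Corollary
\ref{energy} take $f=1$, and let $\chi(t)$ increase to $(t+\eps R^2)_+$,
with $\chi'\le1$. Chords with $w=0$ have $\delta=0$, so the right side is
at most $C\eps R\int_{U_R}|\delta|\,dx$. Since $|\delta|^2\le pE$, Schwarz's
inequality gives
\begin{equation}\label{e1}
\int_{U_R}E\,dx\le C\eps^2R^2V(R),\qquad
\int_{U_R}|\delta|\,dx\le C\eps RV(R).
\end{equation}
Let $M'=\{p\ne0\}\setminus M_0$. The corollary bounds the singular part of
$D\chi(v)$. Its absolutely continuous part on $M'$ is bounded by
(\ref{elem}) and (\ref{e1}). In the limit,
\begin{equation}\label{e2}
\int_{M'}p^2\,|D(v+\eps R^2)_+|\le C\eps RV(R).
\end{equation}

Let $S_r$ be the set of upper ends of chords in $U_r$. For small $\eps$,
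(\ref{elem}) and (\ref{e1}) give
\begin{equation}\label{e3}
\tfrac14V(r)\le\int_{S_r}p^2\le V(r).
\end{equation}
Recall that $M'$ is open and closed in $\{p\ne0\}$. So (\ref{e2}) and the
coarea formula provide $r\in(R/2,R)$ with
$$
\int_{\{p>0\}}p^2|D1_{S_r}|\le CV(R)/R .
$$
We may suppose $\mu$ irrational. Apply Lemma \ref{iso} in graph coordinates
at the upper end of $\tau_0$. It gives $R_0>0$, independent of $\eps$, such
that for $R\le R_0$
$$
V(R)\le R^\mu\quad\Longrightarrow\quad V(R/2)\le(R/2)^\mu .
$$
Finally $U_{R_0}\subset\{-\eps R_0^2<w<0\}$, so $V(R_0)\le R_0^\mu$ for small
$\eps$. The proposition follows by iteration.
\end{proof}

\section{Proof of Theorem \ref{main}}

By compactness, the zeros of $p$ have order at most some $m$. Put
$N=n+2m$, and let $\omega$ be $p^2$ times area on $M$. Comparing $p$ with
its Taylor polynomial of degree $m$, we see that geodesic balls $B$ of small
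radius $r$ satisfy
\begin{equation}\label{doub}
\sup_B|p|\ge cr^m,\qquad\omega(B)\ge cr^N,\qquad\omega(2B)\le C\omega(B).
\end{equation}
We also use the Remez inequality \cite{BrG}: a polynomial of given degree is
bounded on a ball by a constant times its supremum on any subset of given
relative measure. Suppose that $S\subset M$ has diameter $O(r)$ and area at
least $cr^n$, and that $h$ is bounded in $C^{m+2}(M)$. By Taylor's formula,
for each fixed $t$,
\begin{equation}\label{remez}
|h|\le C_t\big(\sup_S|h|+r^{m+2}\big)\qquad
\mbox{within distance $tr$ of }S .
\end{equation}
This lets us continue an approximate symmetry from a small part of a ball
to a definite part of a larger ball.

\begin{lem}\label{cont}
There is $c_0>0$ such that for every $\theta\in(0,1)$ some $\eta>0$ has the
following property. Let $v=w+\psi$, with $|D\psi|\le\eta$. Let $B$ be a ball
of radius $r\le\eta$ on which $|p|\le\eta$, and let $B^+=B\cap\{p>0\}$.
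Suppose that $\omega(B^+\cap\{v>k\})\ge\theta\,\omega(B)$ and
\begin{equation}\label{small}
\int_{B^+}p^2|D(v-k)_+|+\int_{B^+\cap\{v>k\}}pE\le\eta\,\omega(B).
\end{equation}
Then $\omega(4B\cap\{v>k-8r\})\ge c_0\,\omega(B)$.
\end{lem}

\begin{proof}
Fix $\theta$, and take any sequence of such data with $\eta\to0$. It
suffices to prove the conclusion along a subsequence. Let
$\sigma=\sup_B|p|$. Rescale $M$ by $1/r$ about the centre of $B$. Along a
subsequence, $M$ converges to a vertical hyperplane, and $p/\sigma$
converges locally uniformly to a polynomial $q$ of degree at most $m$, with
$\sup|q|=1$ on the unit ball. In particular $\omega(B)$ is comparable to
$\sigma^2r^n$.

Up to a set of arbitrarily small measure, the part of the unit ball where
$q>0$ is covered by finitely many balls compactly contained in it. Along a
subsequence, $\{v>k\}$ fills a fixed positive fraction of one of these.
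Apply Poincar\'e's inequality to $(v-k)_+$ there, and use (\ref{small}). We
obtain $c'>0$ and a set $S^+\subset B$ of upper ends of chords, of area at
least $c'r^n$, on which
$$
v>k,\qquad p\ge c'\sigma,\qquad E=o(\sigma),\qquad
v=\mbox{constant}+o(r).
$$
Since $|D\psi|=o(1)$, also $w=w_0+o(r)$ on $S^+$ for some constant $w_0$.
Moreover $|\delta|=o(\sigma)$, so $\tilde p/p\to1$. Hence the lower ends of
these chords form a set $S^-$ of diameter $O(r)$ and area at least
$c'r^n/2$, on which $|p|\le2\sigma$. By (\ref{remez}), $|p|=O(\sigma)$
within distance $r$ of $S^-$.

Let $\rho$ be a smooth function equal near $M$ to the signed distance,
positive outside $G$. Near $M$, $\rho_z$ is the value of $p$ at the nearest
point of $M$. Put $W(x,z)=\rho(x,w_0-z)$. On $S^+$ we have
$W(x,b)=\rho(x,a+o(r))=o(\sigma r)$. By (\ref{remez}), and since
$\delta=o(1)$, at distance $O(r)$ from $B$ we have
\begin{equation}\label{W}
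W=o(\sigma r)\ \mbox{ on }M,\qquad DW=D\rho+o(1)\ \mbox{ in }\R^{n+1}.
\end{equation}

The polynomial $q$ belongs to a compact family of nonzero polynomials. So
there are $c_1\in(0,1)$, depending only on $n$ and $m$, and a ball $B'$ of
radius $c_1r$, lying higher than all of $B$, such that $3B'\subset4B$ and
$|p|\ge c_1\sigma$ on $3B'$. Thus $\omega(B')\ge c_0\,\omega(B)$, with $c_0$
independent of $\theta$.

Fix a chord $(x_1,a_1,b_1)$ with upper end in $S^+$. We claim that every
chord $(x,a,b)$ with an end in $B'$ satisfies
\begin{equation}\label{ends}
b\ge b_1,\qquad a\ge a_1-7r .
\end{equation}
This is clear if $p<0$ on $B'$. If $p>0$, then $(x,b)\in B'$ and
$\rho(x,b+c_1r)\ge c_1^2\sigma r$. Apply (\ref{W}) along the normal segment
from $M$ to $(x,b+c_1r)$. We get $W(x,b+c_1r)>0$. So $(x,w_0-b-c_1r)$ is
outside $\overline G$. This point lies below $(x,b)$, because
$2b>a_1+b_1=w_0+o(r)$. Hence $a>w_0-b-c_1r$, which proves (\ref{ends}).

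Finally, $v$ is increasing in $a$ and $b$, $|D\psi|=o(1)$, and
$|x-x_1|\le5r$. So $v>k-8r$ almost everywhere on $B'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. $M_0$ is not empty.} Suppose it is. Let $\tau_0$ be a limit of
chords with $w\to0$. By Lemma \ref{plane}, $p=0$ at $\tau_0$. Take $v$ as in
Section 4, and put $\Omega(k)=\omega(\{v>k\})$. Then
$\Omega(-\eps R^2)=V(R)$, $\Omega(k)>0$ for $k<0$, and $\Omega(k)\to0$ as
$k\uparrow0$. We bound $\Omega$ from below by a covering argument of
Krylov--Safonov type, followed by De Giorgi's iteration.

Let $\theta$ be small and $\eta$ as in Lemma \ref{cont}. Take $\eps$ so
small that $|D\psi|\le\eta$, and then $k<0$ close to $0$. By (\ref{doub}) we
can choose $d=C_\theta\Omega(k)^{1/N}$ so that $\theta\,\omega(B)>\Omega(k)$
for all balls of radius at least $d$. Let $k'=k+8d$. We claim that
\begin{equation}\label{half}
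\Omega(k')\le\tfrac12\Omega(k).
\end{equation}

We may assume $k'<0$. Let $S$ be the open set of upper ends of chords with
$v>k'$. For each point of $S$ take the largest ball $B$ centred there with
$\omega(S\cap B)=\theta\,\omega(B)$. Its radius is less than $d$. For $k$
close to $0$ we have $d\le\eta$, and $|p|\le\eta$ on $B$. By Vitali's lemma,
select such balls $B_i$ so that the $4B_i$ are disjoint and the $20B_i$
cover $S$. By (\ref{e3}), maximality and (\ref{doub}),
$$
\Omega(k')\le4\,\omega(S)\le4\theta\sum\omega(20B_i)\le C\theta\sum\omega(B_i).
$$
Apply Lemma \ref{cont} at the level $k'$. By (\ref{e1}) and (\ref{e2}), the
balls violating (\ref{small}) contribute at most $C\eps\eta^{-1}\Omega(k)$
to the last sum. The others contribute at most $c_0^{-1}\Omega(k)$. Choosing
first $\theta$ and then $\eps$ small, we obtain (\ref{half}).

Iterate $k\mapsto k'$ as long as the level is negative. By (\ref{half}) the
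total increase is at most $C\Omega(k)^{1/N}$. The levels cannot converge to
a negative number, since $\Omega$ would vanish there. Hence
$|k|\le C\Omega(k)^{1/N}$. So for every small $\eps$ we have
$V(R)\ge c_\eps R^{2N}$ for small $R$. This contradicts Proposition
\ref{hopf} with $\mu>2N$.

\medskip
\noindent\emph{Step 2. $M_0$ is dense in $M$.} This will finish the proof,
since $M_0$ is invariant under $z\mapsto-z$.

If it is not dense, there is a small open geodesic ball $B_0$, disjoint from
$\overline{M_0}$, with a point $P=(x_0,z_0)\in\overline{M_0}$ on its
boundary. By Lemma \ref{plane}(iii), $p(P)=0$. The hypersurface $M$ and its
mirror image share the open set $M_0$, with the same outer normals. So they
have contact of infinite order at $P$. Take $\tau_0=(x_0,-|z_0|,|z_0|)$.

By Condition F, for small $r$ there is a ball $B$ of radius $cr$, within
distance $r$ of $P$, such that $2B\subset B_0$ and $|p|\ge cr^m$ on $2B$.
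Because the contact is of infinite order, each $(x,z)\in B$ has a partner
$(x,z^*)\in M$ with
$$
z+z^*=O(r^\infty),\qquad p(x,z)+p(x,z^*)=O(r^\infty).
$$
The partner is not in $\overline{M_0}$, since otherwise its mirror image
would be a point of $\overline{M_0}$ in $2B$.

By Lemma \ref{plane}(i), the one of these two points at which $p<0$ has
height at most $-c'r^m$. So the one at which $p>0$ lies above it. For almost
every $x$ the latter is the upper end of a chord, whose lower end is not
below the former. This chord has $-O(r^\infty)\le w<0$, and is within
distance $Cr$ of $\tau_0$. For fixed $\eps$ and small $r$ it belongs to
$U_{2Cr}$. The projection of $B$ has measure at least $cr^{n+m}$. Hence
$V(2Cr)\ge cr^N$, which contradicts Proposition \ref{hopf} with $\mu>N$.
\end{proof}

\section{Proof of Theorem \ref{surf}}

Now $n=2$. By hypothesis, each component of the intersection of $G$ with a
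vertical line is a chord. So every point of $\{p\ne0\}$ is an end of a
chord, and $\CC$, being a continuous image of $G$, is connected. If $M_0$ is
not empty, Lemma \ref{plane} gives $w\equiv0$, and $M$ is symmetric. We
therefore suppose that $M_0$ is empty, so that $p=\tilde p=0$ on $\KK$, and
seek a contradiction. Put
$$
\gamma=|p|+|\nabla p|+|\nabla^2p| .
$$

\begin{lem}\label{two}
There is an elliptic $\Theta$ satisfying {\rm(\ref{drift})} with
$f=\gamma+\tilde\gamma$.
\end{lem}

\begin{proof}
Where $p$ is small, let $T=e\times\nu/|e\times\nu|$, $q=Le\cdot e$ and
$s=Le\cdot T$. The identities $Ae=\nabla p$ and
$\Delta p=\nabla H\cdot e-|A|^2p$ show that
\begin{equation}\label{gam}
q,\ s,\ \nabla q,\ \nabla s,\ \nabla H\cdot e\quad\mbox{are all }O(\gamma).
\end{equation}
In the orthonormal frame $T$, $(e-p\nu)/\sqrt{1-p^2}$ we have
$$
A_{22}=\frac{q+\frac12Hp^2}{1-p^2},\qquad A_{12}=\frac s{\sqrt{1-p^2}},
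\qquad A_{11}=H-A_{22}.
$$
So $g(\kappa)$ is a $C^3$ function of $(H,q,s,p)$, even in $s$ and even in
$p$. Its derivative in $H$ is positive for small $p$. Integrate its
differential along the segment between the values at the two ends, and
divide by the coefficient of $H-\tilde H$. For chords near $\KK$ the Main
Assumption becomes
\begin{equation}\label{norm}
H-\tilde H+\alpha(q-\tilde q)+2\beta(s-\tilde s)\le C(p+\tilde p)|\delta| .
\end{equation}
Here $\alpha,\beta$ are $C^2$ functions of the eight variables, and
$\beta=0$ when $s=\tilde s=0$. When $p=\tilde p=0$, the matrix
$\left(\begin{smallmatrix}1&\beta\\ \beta&1+\alpha\end{smallmatrix}\right)$
is a positive multiple of an average of $F'$, so it is positive definite.
This says exactly that
$$
\Theta=2I+\alpha\,e\otimes e+\beta(e\otimes T+T\otimes e)
$$
is elliptic. Since $\beta=O(f)$ and $T-\tilde T=O(|\delta|)$, (\ref{norm})
gives $\Theta:(L-\tilde L)\le Cf|\delta|$.

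It remains to estimate the sum in (\ref{var}). By (\ref{gam}) the gradient
of $\beta T$ on $M\times M$ is $O(f)$, so it contributes
$O(f(|\delta|+E))$. The coefficient $\alpha$ is differentiated along
$$
X_{e\otimes e}=-\tfrac12(p^2\nu'-\tilde p^2\tilde\nu')=O(f|\delta|).
$$
Along this field the ends have horizontal speed $O(f|\delta|)$ and vertical
speed $O(|\delta|+E)$. By (\ref{gam}), all eight variables then have
derivatives $O(f(|\delta|+E))$.
\end{proof}

The next two lemmas are set in a coordinate chart. Given $c_0>0$, call a
disc $B$ of radius $r$ \emph{good} if there is $\sigma>0$ such that
$p\le\sigma$ on $2B$, and each $x\in B$ with $p(x)>0$ is the vertex of a
sector of radius $r$ and angle $c_0$ on which
\begin{equation}\label{sector}
p(y)\ge c_0\big(p(x)+\sigma|y-x|^2/r^2\big).
\end{equation}
Our choice of discs is modelled on the decomposition of Fefferman and Phong
\cite{FP}.

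\begin{lem}\label{discs}
Let $p$ be $C^3$ near a compact set $K\subset\R^2$. For some $c_0>0$, the set
$K\cap\{p>0\}$ is covered by good discs $B_j$, of radii $r_j$, with
$\sum r_j\sup_{B_j}\gamma<\infty$.
\end{lem}

\begin{proof}
We may assume $|D^3p|\le1$. Let $\theta$ be a small constant. For $x$ with
$p(x)>0$, let $\Lambda$ be the operator norm of $D^2p(x)$, and define
$\ell=\ell(x)>0$ by
$$
p(x)+\ell|Dp(x)|=\ell^2(\Lambda+\ell).
$$

\emph{The disc about $x$ of radius $r=\theta\ell$ is good.} Put
$\sigma_0=p(x)+r|Dp(x)|$. On the doubled disc,
$|Dp-Dp(x)|\le2\theta\sigma_0/r$ and $p\le3\sigma_0$. If
$r|Dp(x)|\le\sigma_0/4$, then $p\ge\sigma_0/8$ there, and any sector will do.
Otherwise $p$ has derivative at least $\sigma_0/(8r)$ in all directions
close to that of $Dp(x)$.

\emph{If $\Lambda>\ell$ and $\Lambda$ is an eigenvalue of $D^2p(x)$, the
disc of radius $\theta\Lambda$ is good.} On the doubled disc
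$p\le C\Lambda^3$, and the second derivative of $p$ is at least $\Lambda/2$
in all directions close to the eigenline. At any point, those of these
directions in which the first derivative is nonnegative contain an arc of
fixed length.

Put $R=\theta\max(\ell,\Lambda)$. Then $\gamma\le CR$ on $B(x,R)$. By
Vitali's lemma we cover $K\cap\{p>0\}$ by such discs, with
$\sum R^2<\infty$. It remains to treat those for which $\Lambda>\ell$ and
$-\Lambda$ is an eigenvalue, say in the first coordinate direction.

On the part of such a disc where $p>0$, both $\ell(\cdot)$ and $|D^2p|$ are
at most an absolute constant times $\Lambda$. Cover that part by good discs
$B_j$ of the first kind, with the $\frac15B_j$ disjoint. They lie in a disc
$B^*$ of radius $CR$ on which $\partial_1^2p\le-\Lambda/2$ and
$\gamma\le CR$. In $\frac15B_j$ there is a sector of area $cr_j^2$ on which
$0<p\le C\Lambda r_j^2$. Hence
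$$
\sum r_j\le C\int_{B^*\cap\{p>0\}}\sqrt{\Lambda/p}.
$$
A line in the first coordinate direction meets $B^*\cap\{p>0\}$ in an
interval $(t_0,t_1)$, on which $p\ge\frac\Lambda4(t-t_0)(t_1-t)$. So the
integral along each line is at most $2\pi$. Thus $\sum r_j\le CR$, and these
discs contribute at most $CR^2$.
\end{proof}

The next proof adapts the truncation method for equations with measure data
\cite{BG}.

\begin{lem}\label{L1}
Let $B$ be a good disc of radius $r$. On $2B\cap\{p>0\}$ let $u$ be locally
Lipschitz and $h\ge0$ measurable, with $|Du|\le C(h+h^2)$ and
$$
\int_{\{k<u<k+l\}}h^2p^2\le l\,\Phi\qquad\mbox{for all }k\in\R,\ l>0 .
$$
Put $h=0$ where $p\le0$. Then
$$
\int_{B\cap\{h\le1\}}hp^2\le Cr\,\Phi\,
\big(|B\cap\{h>0\}|/r^2\big)^{1/12}.
$$
\end{lem}

\begin{proof}
Dividing lengths and $u$ by $r$, and $p$ by $\sigma$, we may assume
$r=\sigma=1$. Let $d\omega=p_+^2dx$. There is a finite family of discs,
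depending only on $c_0$, such that each sector contains one of them. Let
$u_i$ be the medians of $u$ on those which lie in $\{p>0\}$. For $0<l\le1$
put $N_l=\{\min_i|u-u_i|<l\}$.

Let $x\in B\cap\{p>0\}$ lie outside $N_l$. For a set of directions of fixed
measure in its sector, $u$ varies by at least $l$ on the part of the ray
lying in $N_l$. Integrate over these directions, and use
$h\le cl+h^2/(cl)$ with $c$ small. We get
$$
l^2\le C\int_{N_l}\mathsf K(x,y)h(y)^2\,dy,
$$
where $\mathsf K=|x-y|^{-1}$ if (\ref{sector}) holds and $\mathsf K=0$
otherwise. For fixed $y$, (\ref{sector}) forces $p(x)\le Cp(y)$ and
$|x-y|\le C\sqrt{p(y)}$. So the norm of $\mathsf K(\cdot,y)$ in
$L^{6/5}(\omega)$ is at most $Cp(y)^2$. The inequalities of Minkowski and
Chebyshev give $\omega(B\setminus N_l)\le C(\Phi/l)^{6/5}$. Therefore
$$
\omega(B\cap\{h>t\})\le Cl\,\Phi/t^2+C(\Phi/l)^{6/5}.
$$
For $\Phi\le t\le1$ take $l=\Phi^{1/11}t^{10/11}$. The right side becomes
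$C(\Phi/t)^{12/11}$, and this bound is trivial for $t<\Phi$. The left side is
also at most $|B\cap\{h>0\}|$. Integrate the smaller of the two bounds over
$0<t<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surf}]
For $k_1\in(k_0,0)$ let
$$
\Phi=\int_{\{w>k_1\}}(\gamma+\tilde\gamma)|\delta|\,dx<\infty .
$$
Apply Corollary \ref{energy} and Lemma \ref{two} with $\psi=0$, letting
$\chi(t)$ tend to $\min((t-k)_+,l)$. We obtain
\begin{equation}\label{flux}
\int_{\{k<w<k+l\}}E\,dx\le Cl\,\Phi\qquad(k\ge k_1,\ l>0).
\end{equation}
On $\{p>0\}\subset M$ put $u=\max(w,k_1)$ and
$h=\sqrt{E/p}\;1_{\{w>k_1\}}$. By (\ref{elem}) and (\ref{flux}), these
satisfy the hypotheses of Lemma \ref{L1}, with $C\Phi$ in place of $\Phi$.
Also
$$
\int_{\{w>k_1\}}\gamma|\delta|\,dx\le\int_{\{p>0\}}\gamma hp^2 .
$$
By (\ref{flux}), the set $\{h>1\}$ contributes at most $C|k_1|\Phi$. For the
rest, use Lemma \ref{discs} in finitely many charts. By Lemma \ref{L1} it
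contributes at most
$$
C\Phi\sum_jr_j\,\sup_{B_j}\gamma\,\big(|B_j\cap\{h>0\}|/r_j^2\big)^{1/12}.
$$
The discs do not depend on $k_1$, and $w<0$ on $\CC$. So this sum tends to
$0$ as $k_1\to0$, by dominated convergence.

The term with $\tilde\gamma$ is treated in the same way on $\{p<0\}$. Thus
$\Phi\le\frac12\Phi$ for $k_1$ close to $0$, and $\Phi=0$. By (\ref{flux})
and (\ref{elem}), $w$ is locally constant on the nonempty set $\{w>k_1\}$.
As $\CC$ is connected, $w$ is constant, so $w\equiv0$. This contradicts the
assumption that $M_0$ is empty.
\end{proof}

\section{Open problems}

For $n\ge3$ we make no claim about hypersurfaces violating Condition F.
Both of our proofs also use more smoothness than is needed to state the
Main Assumption.

\begin{problem}
What is the least regularity of $M$ for which Theorem \ref{surf} holds for
all $g$?
\end{problem}

\begin{problem}
Does Theorem \ref{main} hold when $g$ is only $C^1$?
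\end{problem}

\end{document}
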